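\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}

\title[An infinite finitely presented nilsemigroup]{A short construction of an infinite finitely presented nilsemigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short self-contained proof of the theorem of Ivanov-Pogodaev and Kanel-Belov that an infinite finitely presented semigroup can satisfy the identity $x^9=0$. The same construction lowers the exponent to $2$.

In a nonzero word, every second letter belongs to a cyclic counter. The counter letters can apply the defining relations to the word formed by the remaining letters. A long nonzero periodic word therefore gives another one with half the period, and this cannot continue indefinitely.

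MSC: 20M05.

Keywords: finitely presented semigroups, Burnside-type problems, self-simulation.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to give an elementary proof of the following result.

\medskip
{\bf Theorem.} {\it There is an infinite finitely presented semigroup $S$ with zero in which $x^9=0$ for all $x$. Moreover, $S$ has an infinite finitely presented subsemigroup in which $x^2=0$ for all $x$.}
\medskip

The first assertion is the main theorem of I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov \cite{short,long}. The second has the least possible exponent and appears to be new.

A problem of Burnside type asks whether a condition on the powers of elements forces a finitely generated object to be finite. For semigroups with $x^2=0$, Thue's square-free words give a counterexample. For groups of large odd exponent, counterexamples were found by P.~S.~Novikov and S.~I.~Adian. Both constructions use infinitely many defining relations. This leads to the following question from the Sverdlovsk Notebook; see \cite{long} for its history.

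\medskip
{\bf Question (L.~N.~Shevrin, M.~V.~Sapir).} {\it Can a finitely presented nilsemigroup be infinite?}
\medskip

The solution in \cite{short,long}, published in detail in \cite{I,II,III}, is geometric. Words encode paths on a hierarchy of square complexes. One has to prove that the complexes are uniformly elliptic, colour them deterministically, and bring arbitrary words to a canonical form. In \cite[\S2.1]{long} the problem is also restated in terms of a chain of reversibly interacting automata, which is the point of view taken here. A finitely presented semigroup with a non-nilpotent nil ideal was obtained in \cite{IM}.

The analogous questions for groups and algebras were recently answered in a preprint of OpenAI \cite{OAI}. The nil algebra constructed there is given by semigroup relations, so it also yields an infinite finitely presented nilsemigroup, although the main statements of \cite{OAI} give no common exponent. It uses a hierarchy of rewriting systems over growing alphabets, each simulating the next by means of moving heads, a certificate verifier and a program fixed point.

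Our proof also rests on self-simulation, an idea of G\'acs \cite{Gacs} that Durand, Romashchenko and Shen \cite{DRS} applied to aperiodic tilings. The closest earlier work in method is \cite[\S2]{OAI}, which carries out the same three tasks that we list in \S\ref{properties}. The simplification is that here one letter of the simulated word is stored in one letter, and each check is performed by a single letter that never moves. No complexes, heads, Turing machines or recursion theorem are needed.

Three smaller ingredients are classical. The underlying pattern of letters is that of a Toeplitz word \cite{JK}. The graph in Theorem~\ref{graph} is a branching program \cite{Lee}. The observation that a deterministic computation may safely be run in both directions goes back to Post \cite{Post}. No result of the cited papers is used in the proofs.

\section{Plan of the proof}

\subsection{Scheme of the construction}
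Each letter has a \emph{type}, which the relations never change, and a \emph{state}, which they may change.

\smallskip
1. Zero relations on the types force \emph{working} and \emph{data} positions to alternate. The types at working positions count modulo $23$.

2. A working letter sees the eight nearest data letters. By changing its own state, it can check a condition on them and, if the condition holds, \emph{raise a flag}.

3. A data letter may change when the two working letters at distance $7$ have raised suitable flags and the working letters between them are idle. The flags certify that this change is an application of a defining relation to the word formed by the data letters. Another flag reports a violation of step 1 in that word.

4. The conditions in step 2 refer to states, and are also checked by means of states. There is enough room for this: with $k$-digit states the checks need $O(k^2)$ states, while $23^k$ are available.

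\subsection{Properties of the relations}\label{properties}
Let $\sigma(w)$ be obtained by inserting idle counter letters between the letters of a word $w$ of length at least $8$. We prove three properties.

\begin{description}
\item[1. Simulation] If $w=0$, then $\sigma(w)=0$.
\item[2. Soundness] If $w\ne0$, then $\sigma(w)\ne0$.
\item[3. Cleaning] Every long nonzero word can be brought to the form $\sigma(w)$, apart from at most eight letters at each end, without changing its data letters.
\end{description}

The second property makes the semigroup infinite. The first and third allow us to halve the period of a nonzero periodic word.

\section{Main components of the proof}

\subsection{Letters and windows}
Put $q=23$ and $k=20$.

\begin{definition}
A \emph{letter} is a column of $k+1$ elements of $\Z_q$, numbered $0,\dots,k$. Entry $0$ is its \emph{type}. The other entries form its \emph{state}, an element of $Q=\Z_q^k$. Thus a word is a table with rows $0,\dots,k$.

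A \emph{window} is a word $y=y_1\dots y_8$ of length $8$. Its \emph{halves} are $y_1y_3y_5y_7$ and $y_2y_4y_6y_8$. Four letters \emph{count} if their types are $t,t+1,t+2,t+3$ for some $t\in\Z_q$. A window is \emph{regular} if exactly one of its halves counts. The positions of that half are called \emph{working} positions, and the other four are \emph{data} positions. A word is \emph{regular} if it has length at least $8$ and all its factors of length $8$ are regular.
\end{definition}

Two successive windows of a regular word share a half, so they agree on the parity of the working positions. Hence working and data positions alternate along a regular word, and the kind of a position can be read from any window containing it. The type increases by $1$ from each working position to the next.

\begin{definition}
A position $m$ of a word $W$ is \emph{inner} if there are at least seven letters on each side of it. Its \emph{view} is then the window
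\[
W_{m-7}W_{m-5}W_{m-3}W_{m-1}W_{m+1}W_{m+3}W_{m+5}W_{m+7}.
\]
A \emph{test} is a pair $g=(i,\rho)$ with $0\le i\le k$ and $\rho\in\Z_q^8$. A window \emph{passes} $g$ if its row $i$ equals $\rho$.
\end{definition}

\begin{definition}\label{flags}
Fix pairwise distinct states $e$ (\emph{idle}), $f$ (\emph{failure}), $z$, and $\ell_g,r_g$ for every test $g$. The $2(k+1)q^8+1$ states $z,\ell_g,r_g$ are called \emph{flags}. To each flag $s$ we attach a set $X(s)$ of windows. Write $g=(i,\alpha\beta)$ with $\alpha,\beta\in\Z_q^4$.

\smallskip
1) $X(z)$ consists of the windows that are not regular.

\smallskip
2) $X(\ell_g)$ consists of the regular windows $y$ in which either
\begin{itemize}
\item position $8$ is a working position and row $i$ of $y_1y_3y_5y_7$ is $\alpha$, or
\item position $8$ is a data position and the states of $y_1,y_3,y_5,y_7$ are $\ell_g,e,e,e$.
\end{itemize}

3) $X(r_g)$ consists of the regular windows $y$ in which either
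\begin{itemize}
\item position $1$ is a working position and row $i$ of $y_2y_4y_6y_8$ is $\beta$, or
\item position $1$ is a data position and the states of $y_2,y_4,y_6,y_8$ are $e,e,e,r_g$.
\end{itemize}
\end{definition}

The definition gives at once:
\begin{itemize}
\item[$(*)$] Membership in $X(\ell_g)$ does not depend on the state of the last letter. Membership in $X(r_g)$ does not depend on the state of the first letter.
\end{itemize}

\subsection{The graph of states}
Let $\Gamma$ be a directed multigraph whose arrows are labelled by tests. For a window $y$, let $\Gamma_y$ be obtained by keeping all vertices and only those arrows whose labels $y$ passes. Two vertices are \emph{connected} if a path joins them when directions are ignored.

\begin{theorem}[On the graph of states]\label{graph}
There is such a multigraph $\Gamma$ with vertex set $Q$ that has the following properties for every window $y$:

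\textup{(a)} every state is connected in $\Gamma_y$ to exactly one of $e$ and $f$;

\textup{(b)} a flag $s$ is connected to $e$ in $\Gamma_y$ if and only if $y\in X(s)$.
\end{theorem}

\begin{proof}
Row $0$ of a window determines whether it is regular and which positions are working. The remaining conditions in Definition~\ref{flags} only prescribe certain entries of the table, so they can be checked row by row. That is, for every flag $s$ and every $\tau\in\Z_q^8$ there are sets $P(s,\tau,i)\subseteq\Z_q^8$, possibly empty, such that a window with row $0$ equal to $\tau$ belongs to $X(s)$ exactly when its row $i$ belongs to $P(s,\tau,i)$ for all $i=1,\dots,k$.

Choose distinct states $[s,\tau,i]$, $1\le i\le k$, different from $e$, $f$ and the flags. This is possible, because the total number of states used is
\[
2+\bigl(2(k+1)q^8+1\bigr)\bigl(1+kq^8\bigr)\le 2+43\cdot21\,q^{16}<q^{20}=|Q|.
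\]
Put $[s,\tau,k+1]=e$. For every $\rho\in\Z_q^8$ draw the following arrows:
\begin{itemize}
\item from each flag $s$ to $[s,\rho,1]$, with label $(0,\rho)$;
\item from each $[s,\tau,i]$ with $i\le k$, an arrow with label $(i,\rho)$, leading to $[s,\tau,i+1]$ if $\rho\in P(s,\tau,i)$ and to $f$ otherwise;
\item from each unused state to $f$, with label $(0,\rho)$.
\end{itemize}
There are no directed cycles, and no arrow leaves $e$ or $f$. In $\Gamma_y$ exactly one arrow leaves every other vertex. Following the arrows of $\Gamma_y$ from any vertex, we therefore arrive at $e$ or at $f$. The outcome is the same for the two ends of an arrow, and hence for any two connected vertices. This proves (a). The path from a flag $s$ arrives at $e$ exactly when all the row conditions hold, which proves (b).
\end{proof}

\subsection{The defining relations}
Fix a graph $\Gamma$ as in Theorem~\ref{graph}.

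\begin{definition}
The semigroup with zero $S$ is generated by the letters, subject to the following relations.

\smallskip
(R1) $y=0$ for every window $y$ that is not regular.

(R2) $a=0$ for every letter $a$ whose state is $f$ or $z$.

(R3) $uav=ubv$ whenever $u,v$ are words of length $7$, the letters $a,b$ have the same type, and, for some test $g$, their states are joined by an arrow labelled $g$ and
\[
ua\in X(\ell_g),\qquad av\in X(r_g).
\]
\end{definition}

There are finitely many relations. Adding a generator $0$ and the relations $0a=a0=0$ for all generators $a$ gives an ordinary finite semigroup presentation of $S$.

By $(*)$, the conditions in (R3) are symmetric in $a$ and $b$. An application of (R3) is called a \emph{move} at the position of $a$. Moves take place at inner positions, and they preserve the length and all types. The left sides of (R1) and (R2) are called \emph{forbidden}. A word is zero in $S$ if and only if moves can turn it into a word with a forbidden factor. Two nonzero words are equal in $S$ if and only if moves turn one into the other.

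Consider an inner position of a regular word, with view $y$. The first four letters of $y$ form the odd half of the window ending at this position. The last four form the even half of the window starting there. So Definition~\ref{flags} gives a complete description of the moves at this position.
\begin{itemize}
\item[(W)] At a working position, a move changes the state along any arrow of $\Gamma_y$, in either direction.
\item[(D)] At a data position, a move changes the state along an arrow labelled $g$, in either direction, provided that the states of $y$ are $\ell_g,e,e,e,e,e,e,r_g$.
\end{itemize}
A move does not change the view of its own position. Hence a letter at an inner working position can be given any state connected in $\Gamma_y$ to its present state, with no change elsewhere. In particular, if $y\in X(s)$, then by Theorem~\ref{graph}(b) it can pass from $e$ to $s$ and back. We say that it \emph{raises} and \emph{lowers} the flag $s$.

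\subsection{Self-simulation}
Let $c_t$ be the idle letter of type $t\in\Z_q$. For a word $w=w_1\dots w_n$ put
\[
\sigma_t(w)=w_1\,c_{t+1}\,w_2\,c_{t+2}\cdots c_{t+n-1}\,w_n .
\]

\begin{theorem}[On self-simulation]\label{simulation}
Let $|w|\ge8$ and $t\in\Z_q$. Then $w=0$ in $S$ if and only if $\sigma_t(w)=0$ in $S$.
\end{theorem}

\begin{proof}
Write $\sigma=\sigma_t$. In each window of $\sigma(w)$, one half consists of inserted letters and counts. The other half consists of four consecutive letters of $w$. If $w$ is regular, two of these four stand two places apart in $w$ and have types $j,j+1$, so the four do not count. Thus $\sigma(w)$ is regular whenever $w$ is. Consequently, if $\sigma(w)$ is not regular, both words are zero.

Assume from now on that $\sigma(w)$ is regular. Its working positions are the inserted ones. For any word $W$ with the same types as $\sigma(w)$, let $\overline W$ be the word formed by its data letters. The views of the inner working positions of $W$ are exactly the factors of length $8$ of $\overline W$.

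\smallskip
\emph{Suppose that $w=0$.} Let a move $uav\to ubv$ with label $g$ turn $w$ into $w'$, and let $m$ be the position of this letter $a$ in $\sigma(w)$. The working positions $m-7$ and $m+7$ are inner, with views $ua\in X(\ell_g)$ and $av\in X(r_g)$. Raise the flags $\ell_g$ and $r_g$ there. With working letters shown by their states, the word now contains
\[
u_1\,e\,u_2\,e\,u_3\,e\,u_4\;\ell_g\;u_5\,e\,u_6\,e\,u_7\,e\;\,a\;\,
e\,v_1\,e\,v_2\,e\,v_3\;r_g\;v_4\,e\,v_5\,e\,v_6\,e\,v_7 .
\]
By (D) we can replace $a$ with $b$. By $(*)$ the new views $ub$ and $bv$ still belong to $X(\ell_g)$ and $X(r_g)$, so both flags can be lowered. Hence $\sigma(w)=\sigma(w')$ in $S$.

Repeating this, we may assume that $w$ has a forbidden factor. If this factor is a letter, it also occurs in $\sigma(w)$. If it is a window that is not regular, then it is the view of an inner working position of $\sigma(w)$, and the flag $z$ can be raised there. In both cases $\sigma(w)=0$ by (R2).

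\smallskip
\emph{Suppose that $w\ne0$.} Call a word $W$ with the same types as $\sigma(w)$ \emph{correct} if
\begin{itemize}
\item[(i)] $\overline W=w$ in $S$, and
\item[(ii)] each working letter that is not idle is at an inner position, and its state is connected to $e$ in $\Gamma_y$, where $y$ is its view.
\end{itemize}
The word $\sigma(w)$ is correct. By (ii) and Theorem~\ref{graph}(b), if a working letter of a correct word carries a flag $s$, then its view exists and belongs to $X(s)$.

We claim that moves preserve correctness. A move at a working position changes neither $\overline W$ nor the view of any working position, and it preserves (ii) by (W). Now consider a move with label $g$ at a data position $m$. By (D), positions $m-7$ and $m+7$ carry the flags $\ell_g$ and $r_g$. Their views therefore exist and belong to $X(\ell_g)$ and $X(r_g)$. These views are the windows of $\overline W$ that end and start at the letter being changed. So the change of $\overline W$ is itself a move, and (i) is preserved. By $(*)$ the two views remain in $X(\ell_g)$ and $X(r_g)$, so (ii) still holds at $m\pm7$. The only other working positions whose views can change are $m\pm1$, $m\pm3$ and $m\pm5$, and their letters are idle by (D). This proves the claim.

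Finally, a correct word $W$ has no forbidden factor. It is regular. Its data letters are not forbidden, since $\overline W\ne0$. No working letter has state $f$, by (ii) and Theorem~\ref{graph}(a). No working letter has state $z$, since its view would be a forbidden factor of $\overline W$. Hence $\sigma(w)\ne0$.
\end{proof}

\subsection{Periodic words}
A word $W$ has \emph{period} $p\ge1$ if $W_j=W_{j+p}$ whenever both letters exist.

\begin{theorem}[On the semigroup $S$]\label{semigroup}
The semigroup $S$ has the following properties.

\textup{1.} There are arbitrarily long nonzero words.

\textup{2.} Every word with period $p$ and length at least $\max(p+8,\,2p-15)$ is zero.
\end{theorem}

\begin{proof}
1. The window $c_0c_0c_1c_0c_2c_0c_3c_0$ has no forbidden factor and is too short for a move, so it is nonzero. By Theorem~\ref{simulation}, a nonzero word of length $n\ge8$ gives a nonzero word of length $2n-1$.

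2. Take a counterexample $W$, of length $n$, with $p$ as small as possible. Since $W\ne0$, it is regular. Its windows starting at positions $1$ and $p+1$ coincide. So if $m\in\{1,2\}$ is the first working position, then $m+p$ is also a working position and carries the same type. Hence $p=2p'$, where $p'$ is divisible by $q$. In particular, $p'\ge23$.

Let $w$ be the word formed by the data letters at the $n-14$ inner positions of $W$. It has period $p'$, and
\[
|w|\ \ge\ \frac{n-15}{2}\ \ge\ p-15\ =\ 2p'-15\ \ge\ p'+8 .
\]
By the minimality of $p$, we have $w=0$.

Consider an inner working position of $W$, with view $y$. Its state is not connected to $f$ in $\Gamma_y$, since otherwise $W=0$ by (W) and (R2). By Theorem~\ref{graph}(a) it is connected to $e$, so moves at this position make its letter idle. Do this at all inner working positions in turn; the data letters do not change. In the resulting word, the factor running from the first inner data position to the last one is $\sigma_t(w)$ for some $t$. This factor is zero by Theorem~\ref{simulation}. Hence $W=0$, a contradiction.
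\end{proof}

\begin{proof}[Proof of the main theorem]
The semigroup $S$ is finitely presented. Nonzero words of different lengths are different elements, so $S$ is infinite by Theorem~\ref{semigroup}(1). If $u$ is a word of length $p\ge1$, then $u^9$ has period $p$ and length $9p\ge\max(p+8,2p-15)$. Thus $u^9=0$ by Theorem~\ref{semigroup}(2).

If $p\ge8$, the same theorem gives $u^2=0$. Let $T$ be the subsemigroup of $S$ generated by $0$ and all windows. Then $T$ satisfies $x^2=0$. It is infinite, because prefixes of nonzero words are nonzero. Each of the relations (R1)--(R3) involves at most $15$ consecutive letters, so its application to a product of windows takes place within at most three consecutive windows of that product. Therefore $T$, as a semigroup with zero, is defined by those equalities $U=V$ and $U=0$ that hold in $S$ and in which $U$ and $V$ are products of at most three windows. There are finitely many of them.
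\end{proof}

\end{document}
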